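\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{dfnz}[teo]{Definition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\SS{{\mathbb S}}
\def\CP{{\mathbb{CP}}}
\def\ep{\varepsilon}
\def\Div{\operatorname{div}}

\title{Toric Einstein metrics with prescribed areas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify compact four--dimensional Einstein metrics with positive scalar curvature and two--torus symmetry, allowing cone angles along the invariant spheres. Such a metric is determined by its rod structure and by one flux for each invariant sphere, and the fluxes which occur are described by explicit linear conditions. In particular, a smooth toric Einstein metric on a closed simply connected four--manifold is determined by the areas of its invariant spheres, whatever the second Betti number. The main tool is a sharp inequality between any two solutions, proved by mapping one orbit space to the other through a first order elliptic system.
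\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A classical way to study the Einstein equation in dimension four is to assume that there are two commuting Killing fields. The metric then takes the form
$$
g\,=\,h+G\,,\qquad G=\rho\,\Phi\,,\qquad \det\Phi=1\,,
$$
where $h$ is a metric on the two--dimensional orbit space, $G$ is the Gram matrix of the Killing fields and $\Phi$ is a map into the hyperbolic plane.

If $g$ is Ricci flat, $\rho$ is harmonic and can be used as a coordinate. The equation for $\Phi$ then decouples and becomes a harmonic map equation on $\RR^3$. This leads to the uniqueness theorem of Mazur~\cite{maz} and to the existence theory of Weinstein~\cite{wei}. In Riemannian signature it shows that, once cone angles are allowed and the asymptotics are fixed, the solutions are parametrized by a rod structure and by the lengths of the rods (see Kunduri--Lucietti~\cite{kl} and Li--Sun~\cite{ls1}). With a nonzero Einstein constant, $\rho$ is a further unknown, coupled to $\Phi$ and $h$, and these arguments no longer apply. The purpose of this paper is to prove the corresponding classification for compact solutions with positive Einstein constant.

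For a long time the only known closed simply connected toric examples were the round sphere, the toric K\"ahler--Einstein surfaces and the metrics of Page~\cite{page} and Chen--LeBrun--Weber~\cite{clw}. Infinitely many more have recently been found by Ozuch~\cite{ozu}, Li--Sun~\cite{ls2}, Broder--Lafuente~\cite{bl} and Chu--Stern~\cite{cs},and the possible diffeomorphism types are determined in~\cite{ls2}. Much less is known about uniqueness. There are results for nonnegative sectional curvature~\cite{liu}, for $\SS^4$~\cite{cd}, for $\SS^4$, $\CP^2$, $\SS^2\times\SS^2$ and $\CP^2\#\overline{\CP}{}^2$~\cite{bl}, and for $b_2^+\le1$~\cite{ls2}. For general topology, Liu~\cite{liu} proved that $g$ is determined by the action and the whole metric $h$. To our knowledge, no finite set of invariants was known to determine it.

\begin{dfnz}\label{def}
A \emph{rod structure} is a cyclic sequence $v_1,\dots,v_n\in\RR^2$, $n\ge2$, in which consecutive vectors are independent. Let $P$ be a closed disk with $n$ vertices and edges $I_1,\dots,I_n$. A \emph{conical toric Einstein metric} is a metric $g=h+G$ on $P^\circ\times\RR^2$ with $Ric=3g$, for which there are constants $\kappa_i>0$ with the following property. For each vertex, between $I_i$ and $I_{i+1}$ say, divide $\RR^2$ by the lattice generated by $2\pi v_i/\kappa_i$ and $2\pi v_{i+1}/\kappa_{i+1}$. Then $g$ extends smoothly over the vertex and the two open edges, with the circle generated by $v_j$ collapsed over $I_j$. The \emph{fluxes} of $g$ are
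$$
m_i\,=\,\int_{I_i}|\nabla\rho|\,ds\,,\qquad i=1,\dots,n\,.
$$
\end{dfnz}

If the $v_i$ are primitive in $\mathbb Z^2$ and we divide by $2\pi\mathbb Z^2$, the cone angle over $I_i$ is $2\pi\kappa_i$. The fluxes play the role of the rod lengths.

Every Einstein metric on a closed simply connected four--manifold which is invariant under an effective $T^2$--action is of this form after scaling. Indeed, the Einstein constant is positive by Bochner's theorem, the orbit space is a polygon~\cite{or}, and the distribution orthogonal to the orbits is integrable (see~\cite[Theorem~1.2]{liu}). In this case $\kappa_i=1$, and $2\pi m_i$ is the area of the invariant sphere over $I_i$.

Set $|m|=\sum m_i$ and, for a line $\xi\subset\RR^2$, set $m(\xi)=\sum_{v_i\in\xi}m_i$. We call $m\in(0,\infty)^n$ \emph{admissible} in the following two cases.
\begin{itemize}
\item[(i)] The $v_i$ span at least three distinct lines, and $m(\xi)<|m|/2$ for every line $\xi$.
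\item[(ii)] The $v_i$ span exactly two lines, and $m(\xi)=|m|/2$ for both.
\end{itemize}
A rod structure with exactly two lines is called \emph{static}. We identify two solutions if they differ by an isometry of the polygons preserving $G$ and the labels of the edges. In the static case we also allow a unimodular rescaling of the two lines. Our main result is the following.

\begin{teo}\label{main}
Fix a rod structure. A conical toric Einstein metric with fluxes $m$ exists if and only if $m$ is admissible, and in that case it is unique.
\end{teo}

\begin{cor}\label{areas}
Let $X$ be a closed simply connected four--manifold with an effective $T^2$--action. Two invariant Einstein metrics on $X$ whose invariant spheres have proportional areas are equivariantly homothetic.
\end{cor}

Uniqueness follows from a sharp inequality, proved in Section~\ref{s-uni}. Note that replacing $G$ by $\lambda G$ multiplies both $m_i$ and $\kappa_i^2$ by $\lambda$.

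\begin{teo}\label{ineq}
Any two conical toric Einstein metrics $g$, $\tilde g$ with the same rod structure satisfy
$$
\sum_{i=1}^n\tilde m_i\log\frac{\tilde m_i}{\tilde\kappa_i^2}\ \ge\ \sum_{i=1}^n\tilde m_i\log\frac{m_i}{\kappa_i^2}\,.
$$
Equality holds only if $\tilde g$ coincides with $h+\lambda G$ for some $\lambda>0$.
\end{teo}

Together, the two theorems reduce the smooth problem to a finite--dimensional one.

\begin{cor}\label{var}
For a nonstatic rod structure, the function $\mathcal F(m)=\sum m_i\log(m_i/\kappa_i(m)^2)$ is convex and $C^1$ on the open cone of admissible fluxes. The solutions with all $\kappa_i=1$ correspond bijectively to the critical points of $\mathcal F(m)-\sum(m_i\log m_i-m_i)$.
\end{cor}

A convexity property of cone angles for certain Ricci flat instantons appears in~\cite[Proposition~B.11]{adn}. Conical toric Einstein metrics are already used in~\cite{ls2,bl}, and degree theory in~\cite{bl}. The curvature of toric Einstein metrics has been studied in that work as well, and we claim no priority for the bound $K\le1$ in Section~\ref{s-red}. The treatment of $\Phi$ by a model map follows Weinstein~\cite{wei}.

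In Section~\ref{s-red} we derive the basic estimates and show that the fluxes are always admissible. In Section~\ref{s-uni} we prove Theorem~\ref{ineq} and the uniqueness statements. Section~\ref{s-har} deals with harmonic maps for a given weight $\rho$. Existence is proved in Section~\ref{s-ex}. Section~\ref{s-open} contains some consequences and says what remains open.

\section{The reduced equations}\label{s-red}

Let $\HH$ be the space of unimodular positive quadratic forms on $\RR^2$, with the metric $g_\HH=\frac12\operatorname{tr}(\Phi^{-1}d\Phi)^2$ of curvature $-1$. A line $\RR v$ is an ideal point of $\HH$, with Busemann function $B_v=\log\Phi(v,v)$. We write $B_i=B_{v_i}$. In a unimodular basis starting with $v$,
$$
\Phi=e^{B}(d\phi_1+\eta\,d\phi_2)^2+e^{-B}d\phi_2^2\,,\qquad g_\HH=dB^2+e^{2B}d\eta^2\,,\qquad \nabla^2B=e^{2B}d\eta^2\,.
$$

Let $\psi=\log\rho$ and let $K$ be the Gauss curvature of $h$. For $t\in[0,1]$ we consider the system
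\begin{equation}\label{E}
\Div(\rho\,d\Phi)=0\,,\qquad \Delta\rho=-6\rho\,,\qquad \nabla^2\psi=(K-3)h-\tfrac12d\psi^2-\tfrac t2\Phi^*g_\HH\,.
\end{equation}
A solution of the first equation is called \emph{$\rho$--harmonic}. The Ricci tensor of $h+G$ has horizontal part $Kh-\nabla^2\psi-\frac14\operatorname{tr}(G^{-1}dG)^2$, vertical part $-\frac12\rho^{-1}G\Div(\rho\,G^{-1}dG)$ and no mixed part. Hence $Ric=3g$ is the case $t=1$. The other values of $t$ serve as a homotopy in Section~\ref{s-ex}.

Put $p=|\nabla\psi|^2$, and take an oriented orthonormal frame with $\nabla\psi=\sqrt p\,e_1$. Measuring $\Phi_j=d\Phi(e_j)$ with $t\,g_\HH$, set $E=|\Phi_1|^2+|\Phi_2|^2$ and $\sigma=|\Phi_1|^2-|\Phi_2|^2$. Then~\eqref{E} gives
\begin{equation}\label{comp}
4K=E-p\,,\quad \psi_{11}+\psi_{22}=-p-6\,,\quad \psi_{11}-\psi_{22}=-\tfrac12(p+\sigma)\,,\quad 2\psi_{12}=-\Phi_1\!\cdot\!\Phi_2\,.
\end{equation}

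\begin{lemma}\label{boch}
Every solution of~\eqref{E} satisfies $\Delta K+3\langle\nabla\psi,\nabla K\rangle\ge3(K-1)(K+3)$.
\end{lemma}

\begin{proof}
Let $L=\Delta+\nabla\psi\cdot\nabla$, so that $L\psi=-6$. The associated Bakry--\'Emery tensor is $Kh-\nabla^2\psi=3h+\frac12d\psi^2+\frac t2\Phi^*g_\HH$. The tensor $t\Phi^*g_\HH$ has squared norm $E^2-2|\Phi_1\wedge\Phi_2|^2$, and the target curvature contributes at least $2|\Phi_1\wedge\Phi_2|^2$ to the Bochner formula for $\Phi$. Thus
\begin{align*}
\tfrac12LE&\ge|\nabla d\Phi|^2+3E+\tfrac12p|\Phi_1|^2+\tfrac12E^2\,,\\
\tfrac12Lp&=|\nabla^2\psi|^2+3p+\tfrac12p|\Phi_1|^2+\tfrac12p^2\,.
\end{align*}
By~\eqref{comp} and $\sigma^2+4(\Phi_1\cdot\Phi_2)^2\le E^2$, we have $|\nabla^2\psi|^2\le\frac12(p+6)^2+\frac18(p^2+2p\sigma+E^2)$.

Since $\Phi$ is $\rho$--harmonic, we can write $\Phi_{11}=-\frac12\sqrt p\,\Phi_1+X$, $\Phi_{22}=-\frac12\sqrt p\,\Phi_1-X$ and $\Phi_{12}=Y$. Then $|\nabla d\Phi|^2=\frac14p(E+\sigma)+2|X|^2+2|Y|^2$, and so
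$$
2LK\ge2|X|^2+2|Y|^2+\tfrac14pE+3E+\tfrac38E^2-\tfrac98p^2-9p-18\,.
$$
Differentiating $4K=E-p$ gives $2K_1=\Phi_1\cdot X+\Phi_2\cdot Y+\sqrt p\,(3+\frac34p-\frac14E)$. Expanding $|X+\frac12\sqrt p\,\Phi_1|^2+|Y+\frac12\sqrt p\,\Phi_2|^2\ge0$, we get
$$
2|X|^2+2|Y|^2\ge-4\sqrt p\,K_1+6p+\tfrac32p^2-pE\,.
$$
Therefore $2LK+4\sqrt p\,K_1\ge\frac38(E-p)^2+3(E-p)-18=6(K-1)(K+3)$.
\end{proof}

For a conical toric Einstein metric, smoothness gives the following local descriptions.
\begin{itemize}
\item[(a)] Near an interior point of $I_i$, with $y$ the distance to $I_i$, the functions $\log(\rho/y)$, $B_i-\psi$ and $\eta$ are smooth. Moreover $p\,G(v_i,v_i)\to\kappa_i^2$ as $y\to0$.
\item[(b)] Near a vertex there are normal coordinates $x,y\ge0$, with $I_i=\{y=0\}$, in which $h$ is smooth and invariant under both reflections. The function $\rho/(xy)$ is smooth, even and positive. In the basis $v_i,v_{i+1}$, the form $G$ is uniformly equivalent to $\operatorname{diag}(y^2,x^2)$.
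\end{itemize}
In particular $K$ is smooth on $P$. Multiplying the inequality of Lemma~\ref{boch} by $\rho^3(K-1)_+$ and integrating, we find
\begin{equation}\label{K1}
K\le1\,,\qquad\text{that is,}\qquad E\le p+4\,.
\end{equation}

\begin{lemma}\label{conc}
Consider a solution of~\eqref{E} on an open disk, with $K\le1$ and with $\rho\to0$ at the boundary. Then $\nabla^2\sqrt\rho\le-\sqrt\rho\,h$. The function $\rho$ has a single critical point $o$, which is a nondegenerate maximum. With $\rho_*=\rho(o)$,
\begin{equation}\label{k}
k:=\frac{-\Delta\rho}{|\nabla\rho|^2}\,\le\,\frac{3}{2(\rho_*-\rho)}\,.
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla^2\sqrt\rho=\frac12\sqrt\rho\,(\nabla^2\psi+\frac12d\psi^2)\le\frac12(K-3)\sqrt\rho\,h$. So all critical points are nondegenerate maxima. Their basins under the gradient flow are open, disjoint and cover the disk, hence there is only one. The function $|\nabla\sqrt\rho|^2+\rho$ is nonincreasing along this flow, so it is at least $\rho_*$. This is~\eqref{k}.
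\end{proof}

\begin{prop}\label{nec}
The fluxes of a conical toric Einstein metric are admissible.
\end{prop}

\begin{proof}
Let $\xi=\RR v$. Near the interior of $I_i$, the function $B_v-\psi$ is smooth if $v_i\in\xi$, and $B_v+\psi$ is smooth otherwise. Since $\rho|d\Phi|$ is bounded, the divergence theorem gives
$$
\int_P\rho\,e^{2B_v}|d\eta|^2=\int_P\Div(\rho\nabla B_v)=|m|-2m(\xi)\,.
$$
Thus $m(\xi)\le|m|/2$. Equality forces $\Phi$ to take values in a geodesic, and then the rod structure is static.
\end{proof}

We shall use the convexity of the distance $d$ of $\HH$ (see~\cite{sy}). If $X^\perp,Y^\perp$ are the components of two tangent vectors normal to the geodesic joining their base points, then
\begin{equation}\label{hess}
\nabla^2d\,\big((X,Y),(X,Y)\big)=\frac{(|X^\perp|^2+|Y^\perp|^2)\cosh d-2X^\perp Y^\perp}{\sinh d}\ \ge\ |Y^\perp|^2\tanh d\,.
\end{equation}

\begin{lemma}\label{hu}
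Suppose that $\rho$ is Lipschitz and vanishes on the boundary. Two $\rho$--harmonic maps at bounded distance either coincide, or take values in one geodesic and differ by a translation along it.
\end{lemma}

\begin{proof}
Their distance is a bounded subsolution of $\Div(\rho\nabla\,\cdot\,)$. Logarithmic cutoffs at the boundary have weighted energy tending to zero, so the distance is constant. If it is positive, then~\eqref{hess} shows that the geodesic joining the two maps does not move.
\end{proof}

\section{The comparison inequality}\label{s-uni}

Let $g,\tilde g$ be as in Theorem~\ref{ineq}, with both polygons oriented by the order of the edges. The idea is to construct a map $T$ from $\tilde P$ to $P$ and to use $\Phi\circ T$ as a competitor for $\tilde\Phi$.

On $P^\circ\setminus\{o\}$ let $\vartheta=*d\psi$ and $\omega=\langle\nabla e_1,e_2\rangle$. Then
$$
p\,\omega=\psi_{12}\,d\psi+\psi_{22}\,\vartheta\,,\quad \tfrac12dp=\psi_{11}\,d\psi+\psi_{12}\,\vartheta\,,\quad d\omega=-K\,dA\,,\quad d\vartheta=-(p+6)\,dA\,.
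$$
We consider smooth maps $T$ from a domain in $\tilde P^\circ\setminus\{\tilde o\}$ to $P^\circ\setminus\{o\}$ which solve
\begin{equation}\label{gauge}
T^*\vartheta=*\,d(2\tilde\psi-\psi\circ T)\,.
\end{equation}
Equivalently, there are functions $\alpha,\beta$ with
$$
T^*d\psi=(1+\alpha)\,d\tilde\psi+\beta\,\tilde\vartheta\,,\qquad T^*\vartheta=\beta\,d\tilde\psi+(1-\alpha)\,\tilde\vartheta\,.
$$
The map $T$ need not be injective. We set $q^2=\alpha^2+\beta^2$, and functions on $P$ are tacitly composed with $T$. Define
$$
\Theta=\tilde\rho\,\big(T^*\omega-\tfrac12T^*\vartheta+\tfrac12\log p\ \tilde\vartheta\big)\,,\qquad
\tilde\Theta=\tilde\rho\,\big(\tilde\omega-\tfrac12\tilde\vartheta+\tfrac12\log\tilde p\ \tilde\vartheta\big)\,,
$$
$$
\mathcal D=3\Big(\frac{\tilde p}{p}-1-\log\frac{\tilde p}{p}\Big)+\frac{p+4}{4p}\,\tilde p\,q^2\ \ge\ 0\,.
$$

\begin{lemma}\label{cal}
If $T$ solves~\eqref{gauge}, then
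$$
\tilde\rho\,\mathcal D\,d\tilde A\ \le\ \tfrac14\tilde\rho\,\big(|d\tilde\Phi|^2-|d(\Phi\circ T)|^2\big)\,d\tilde A+d(\tilde\Theta-\Theta)\,.
$$
\end{lemma}

\begin{proof}
Let $\Xi=(\tilde\rho\tilde p/p)\,d\tilde A$. We have $\tilde\rho\,T^*dA=(1-q^2)\,\Xi$ and $d(\tilde\rho\tilde\vartheta)=-6\tilde\rho\,d\tilde A$. Hence
\begin{align*}
d(\tilde\rho\,T^*\omega)&=\big[(1-\alpha)\psi_{22}+\beta\psi_{12}-K(1-q^2)\big]\,\Xi\,,\\
d(\tilde\rho\,T^*\vartheta)&=\big[(1-\alpha)p-(p+6)(1-q^2)\big]\,\Xi\,,\\
d(\tfrac12\log p\ \tilde\rho\tilde\vartheta)&=\big[(1+\alpha)\psi_{11}+\beta\psi_{12}\big]\,\Xi-3\tilde\rho\log p\ d\tilde A\,,\\
\tilde\rho\,|d(\Phi\circ T)|^2\,d\tilde A&=\big[(1+q^2)E+2\alpha\sigma+4\beta\,\Phi_1\!\cdot\!\Phi_2\big]\,\Xi\,.
\end{align*}
By~\eqref{comp}, the terms linear in $\alpha,\beta$ cancel in the following combination:
$$
d\Theta+\tfrac14\tilde\rho\,|d(\Phi\circ T)|^2d\tilde A=-\tilde\rho\,\Big[\tfrac34\tilde p+3\frac{\tilde p}p+3\log p+\frac{3p+12-2E}{4p}\,\tilde p\,q^2\Big]d\tilde A\,.
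$$
Subtract this from the same identity for the identity map of $\tilde P$. The claim follows, because $3p+12-2E\ge p+4$ by~\eqref{K1}.
\end{proof}

\subsection*{Flux coordinates}
By (a), (b) and Lemma~\ref{conc}, exactly one gradient line of $\rho$ runs from each point of $\partial P$ to $o$. The lines from the vertices cut $P$ into sectors, one for each edge.

Fix a small $\ep>0$. Let $\chi$ be the circle--valued function which is constant on gradient lines and satisfies $d\chi=*d\rho$ along $\{\rho=\ep\}$. Then $(\rho,\chi)$ are oriented coordinates on $P^\circ\setminus\{o\}$, and
$$
*d\rho=s\,d\chi\,,\qquad \partial_\rho\log s=-k\,,\qquad s(\ep,\cdot)=1\,.
$$
By~\eqref{k}, $s=1+O(\ep)$ where $\rho=O(\ep)$. So the $\chi$--width of the $i$--th sector tends to $m_i$ as $\ep\to0$.

Let $\ell$ be the distance in $\chi$ to the nearest side of the sector. We claim that, in the $i$--th sector near $\partial P$ and uniformly in $\ep$,
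\begin{equation}\label{sector}
\log\big(p\,G(v_i,v_i)\big)\,,\qquad B_i-\log\frac{\rho}{\rho+\ell}\,,\qquad \eta\qquad\text{are bounded.}
\end{equation}
Away from the vertices this follows from (a). Near a vertex, $x$ and $y$ both decrease along the downward gradient flow. Stokes' theorem for $*d\rho$ then shows that the signed $\chi$--distance to the vertex line equals $x^2-y^2+O((x^2+y^2)^2)$, up to a factor bounded above and below. Hence $y\le2x$ and $x^2\asymp\rho+\ell$ in the sector, and~\eqref{sector} follows from (b).

Define $\tilde\chi,\tilde s,\tilde k$ in the same way. Choose smooth diffeomorphisms $\varphi_\ep$ from the $\tilde\chi$--circle to the $\chi$--circle which match the sectors. We require that $\varphi_\ep'$ be bounded above and below uniformly in $\ep$, and that $\varphi_\ep'\to m_i/\tilde m_i$ inside the $i$--th sector.

\begin{lemma}\label{map}
There are constants $b,C,N>0$ such that, for all small $\ep$, equation~\eqref{gauge} has a smooth solution $T_\ep$ on $\Omega_\ep=\{\ep\le\tilde\rho\le\tilde\rho_*-\ep\}$ with
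$$
\rho\circ T_\ep\le C\tilde\rho\,,\qquad \chi\circ T_\ep=\varphi_\ep(\tilde\chi)\ \text{ on }\{\tilde\rho=\ep\}\,,\qquad \rho\circ T_\ep=\rho_*-b\,\ep^N\ \text{ on }\{\tilde\rho=\tilde\rho_*-\ep\}\,.
$$
\end{lemma}

\begin{proof}
Write $\rho\circ T=\tilde\rho^2Y$. Then~\eqref{gauge} reads
\begin{equation}\label{Y}
s(\tilde\rho^2Y,\chi)\,d\chi=-\tilde\rho^2*dY\,.
\end{equation}

{\bf Step 1: a barrier.} Since $o$ is a nondegenerate maximum, there is $c>0$ with $k\ge c/(\rho_*-\rho)$ on $\{\rho\ge\rho_*/2\}$. We construct an increasing function $R:(0,\tilde\rho_*)\to(0,\rho_*)$ such that $\Gamma=2R/\tau-R'$ is positive and
\begin{equation}\label{bar}
(\log\Gamma)'(\tau)+R'(\tau)\,k(R(\tau),\chi)\ \ge\ \frac{3}{2(\tilde\rho_*-\tau)}\qquad\text{for all }\chi\,.
\end{equation}
Let $\tau_0=\tilde\rho_*/6$ and $A>\max\{\rho_*/\tau_0,\,2\sup\varphi_\ep'\}$. On $(0,\tau_0]$ set
$$
R_1=A\Big(\tau+\frac{\tau^2}{\tau_0}\log\frac{\tau_0}{\tau}\Big)\,.
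$$
This function is increasing and has $\Gamma=A(1+\tau/\tau_0)$. So~\eqref{bar} holds for it even without the term containing $k$.

Define $\tau_1$ by $R_1(\tau_1)=\rho_*/2$, and on $[\tau_1,\tilde\rho_*)$ set $R_2=\rho_*-b(\tilde\rho_*-\tau)^N$. Given $N\ge2$, for small $b$ we have $R_2>\rho_*/2$, $\Gamma>0$ and $(\log\Gamma)'\ge-2/\tau_1$, while $R_2'k\ge cN/(\tilde\rho_*-\tau)$. So~\eqref{bar} holds if we take first $N$ large and then $b$ small.

Let $R$ equal $R_1$ on $(0,\tau_1]$, $\min(R_1,R_2)$ on $[\tau_1,\tau_0]$, and $R_2$ afterwards. At a corner of $R$ the function $\Gamma$ jumps upwards. Thus~\eqref{bar} holds in the sense of distributions.

{\bf Step 2: a truncated problem.} Let $\bar Y=R(\tilde\rho)/\tilde\rho^2$, and let $Y_0$ be its value on the inner boundary $\{\tilde\rho=\tilde\rho_*-\ep\}$. Given continuous $Y\ge Y_0$ and $\chi$ of degree one, put
$$
S=s\big(\tilde\rho^2\min(Y,\bar Y),\chi\big)\,.
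$$
This function lies between two positive constants depending only on $\ep$. Solve
$$
\Div(\tilde\rho^2S^{-1}\nabla\hat Y)=0\,,
$$
with $\hat Y=Y_0$ on the inner boundary and $-\tilde\rho^2S^{-1}*d\hat Y=d\varphi_\ep$ along the outer one. The outward normal derivative is positive, so $\hat Y\ge Y_0$. Let $\hat\chi$ be the primitive of $-\tilde\rho^2S^{-1}*d\hat Y$ which equals $\varphi_\ep$ on the outer boundary. It solves the conjugate equation.

The De Giorgi--Nash estimates bound $(\hat Y,\hat\chi)$ in a H\"older norm, independently of $(Y,\chi)$. By Schauder's theorem there is a fixed point. It is $C^1$ and locally $W^{2,r}$ for all finite $r$, by elliptic regularity.

{\bf Step 3: the truncation is inactive.} At the fixed point $\nabla\chi\perp\nabla Y$. So on $\{Y>\bar Y\}$ we have
$$
\mathcal LY:=\Div(\tilde\rho^2\nabla Y)+\tilde\rho^2R'\,k(R,\chi)\,\langle\nabla\tilde\rho,\nabla Y\rangle=0\,.
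$$
Since $\tilde\rho^2\nabla\bar Y=-\Gamma\nabla\tilde\rho$, inequalities~\eqref{bar} and~\eqref{k} give
$$
\mathcal L\bar Y=-\Gamma|\nabla\tilde\rho|^2\big[(\log\Gamma)'+R'k-\tilde k\big]\le0\,.
$$
A positive maximum of $Y-\bar Y$ would therefore be attained on the outer boundary. This is impossible, since there $\tilde\rho^2\partial_{\tilde\rho}(Y-\bar Y)=\Gamma-S\varphi_\ep'>0$. Hence $Y\le\bar Y$. The pair $(Y,\chi)$ solves~\eqref{Y}, is smooth, and satisfies $\rho\circ T\le R(\tilde\rho)\le C\tilde\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ineq}]
We integrate the inequality of Lemma~\ref{cal} for $T=T_\ep$ and let $\ep\to0$. Let $Z=\exp_{\tilde\Phi}^{-1}(\Phi\circ T)$. The energy is convex along geodesic homotopies and $\tilde\Phi$ is $\tilde\rho$--harmonic. Hence, with $\nu$ the outer normal,
\begin{equation}\label{bd}
\int_{\Omega_\ep}\tilde\rho\,\mathcal D\,d\tilde A\ \le\ \int_{\partial\Omega_\ep}\Big(-\tfrac12\tilde\rho\,\langle\partial_\nu\tilde\Phi,Z\rangle\,d\tilde s_{\partial}+\tilde\Theta-\Theta\Big)\,,
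\end{equation}
where $d\tilde s_\partial$ is arc length.

{\bf Step 1: the inner boundary.} Here $Z$ is bounded and the length tends to zero. The map $T$ sends this curve with degree one to a level curve shrinking to $o$. So the integrals of $\tilde\omega$ and $T^*\omega$ have the same limit, by Gauss--Bonnet, and those of $\tilde\vartheta$ and $T^*\vartheta$ are $O(\ep)$. Moreover $\log p$ and $\log\tilde p$ are $O(|\log\ep|)$. The total contribution tends to zero.

{\bf Step 2: the outer boundary.} This curve is oriented by $-d\tilde\chi$. Put $w=\psi\circ T-\tilde\psi\le\log C$. The integrals of $\tilde\omega$ and $T^*\omega$ are bounded, by Gauss--Bonnet, so they contribute $O(\ep)$. The rest is
$$
\frac12\int\Big[\langle\partial_{\tilde\psi}\tilde\Phi,Z\rangle+\log\frac{p}{\tilde p}+1-s\,e^{-w}\varphi_\ep'\Big]\,d\tilde\chi\,.
$$
In the $i$--th sector, denote by $o(1)$ any function which is uniformly bounded and tends to zero locally uniformly inside the sector. By (a), \eqref{K1} and~\eqref{sector},
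$$
\partial_{\tilde\psi}\tilde\Phi=\nabla B_i+o(1)\,,\qquad |Z|\le C'+|w|\,,\qquad B_i(\Phi)+\psi+\log p=\log\kappa_i^2+o(1)\,,
$$
and the last relation also holds for $\tilde g$. By convexity, $\langle\nabla B_i,Z\rangle\le B_i(\Phi\circ T)-B_i(\tilde\Phi)$. So the bracket is at most
$$
\log\frac{\kappa_i^2}{\tilde\kappa_i^2}+1-w-s\,\varphi_\ep'\,e^{-w}+o(1)(1+|w|)\,.
$$
For $a>0$, the maximum of $1-w-ae^{-w}$ is $-\log a$, and the exponential absorbs the error term when $w$ is very negative. Since $s\varphi'_\ep\to m_i/\tilde m_i$, we conclude that
\begin{equation}\label{fin}
0\le\limsup_{\ep\to0}\int_{\Omega_\ep}\tilde\rho\,\mathcal D\,d\tilde A\le\frac12\sum_i\tilde m_i\log\frac{\kappa_i^2\,\tilde m_i}{\tilde\kappa_i^2\,m_i}\,.
\end{equation}

{\bf Step 3: the equality case.} Suppose that the right hand side of~\eqref{fin} vanishes. Then $p\circ T_\ep\to\tilde p$ locally in measure. Moreover $|\nabla w|^2=\tilde pq^2$ and $|\bar\partial T_\ep|^2=\tilde pq^2/p$ tend to zero in $L^1_{loc}$.

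Identify $P^\circ$ conformally with the unit disk. This identification is Lipschitz, since the edges are geodesics meeting at right angles. The maps $T_\ep$ are then bounded, with $\bar\partial T_\ep\to0$ in $L^2_{loc}$. A subsequence converges in $W^{1,2}_{loc}$ to a holomorphic map $T$, which extends over $\tilde o$. Since $p\circ T=\tilde p$ and $p$ is infinite on $\partial P$, the image lies in $P^\circ$. Also $\tilde\rho=\lambda\,\rho\circ T$ for a constant $\lambda>0$. It follows that $T$ is proper and $T^*h=\tilde h$. Hence $T$ is an isometry.

Along the gradient lines of $\tilde\rho$ we have $s\,\partial_{\tilde\rho}(\chi\circ T_\ep)=e^w\beta$. On a fixed collar of $\partial\tilde P$, the function $e^w/s$ is bounded, and
$$
\int\beta^2\,\tilde s\,\frac{d\tilde\rho}{\tilde\rho}\,d\tilde\chi=\int\tilde\rho\,\tilde p\,\beta^2\,d\tilde A\to0\,.
$$
Hence $\chi\circ T_\ep-\varphi_\ep(\tilde\chi)\to0$ in $L^2$ on the collar, and $T$ preserves the labels of the edges. By (a) and (b), the $\tilde\rho$--harmonic maps $\Phi\circ T$ and $\tilde\Phi$ are at bounded distance. Lemma~\ref{hu} concludes the proof.
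\end{proof}

If $\tilde m=m$, the right hand side of~\eqref{fin} changes sign when $g$ and $\tilde g$ are exchanged. So it vanishes, and $\lambda=1$. This is the uniqueness in Theorem~\ref{main}.

For Corollary~\ref{areas}, normalize both metrics to $Ric=3g$. By uniqueness they differ only by a constant rescaling of $G$, or of its two diagonal entries in the static case. The conditions $\kappa_i=\tilde\kappa_i=1$ force the rescaling to be trivial.

\section{Harmonic maps with a given weight}\label{s-har}

From now on $m$ is admissible with $|m|=1$, and derivatives on the unit disk $D$ are Euclidean. Let $\delta=(1-|z|^2)/2$. Let $\mathcal W_N$ be the set of functions $\rho$ vanishing on $\partial D$ such that $f=-\Delta\rho$ satisfies
$$
|f|\le N\,,\qquad \int_Df=1\,,\qquad \rho\ge\delta/N\,.
$$
This set is bounded in $W^{2,r}$ for every finite $r$. Hence it is compact in $C^1(\bar D)$, and $|\nabla(\rho/\delta)|\le C\delta^{-1/4}$ on it. Given $\rho\in\mathcal W_N$, cut $\partial D$, starting from the point $1$, into arcs $I_i$ with $\int_{I_i}|\nabla\rho|=m_i$. Near boundary points we use conformal half--plane coordinates $\zeta=x+iy=|\zeta|e^{i\theta}$.

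Choose a smooth model map $\Phi_0:D\to\HH$ as follows. Near a vertex $\zeta=0$, let $\Phi_0=\gamma(\log\tan\frac\theta2)$, where $\gamma$ is a unit speed geodesic joining the ideal points of the two edges. Near the interior of $I_i$, let $B_i-\log\delta$ and $\eta$ be smooth up to the boundary. In the static case we take $\Phi_0$ with values in $\gamma$. A partition of unity gives such maps, in a compact family as $\rho$ ranges over $\mathcal W_N$. Both $\log y$ and $\log\tan\frac\theta2$ are $y$--harmonic, with gradient of length $1/y$. Therefore $\tau=\Div(\rho\,d\Phi_0)$ satisfies $|\tau|\le C\delta^{-1/4}$.

\begin{prop}\label{harm}
For every $\rho\in\mathcal W_N$ there is a unique $\rho$--harmonic map $\Phi$ at bounded distance from $\Phi_0$, where in the static case we prescribe $\Phi(0)\in\gamma$. It depends continuously on $\rho$ in $C^1_{loc}$. Uniformly on $\mathcal W_N$,
$$
d(\Phi,\Phi_0)\le C\,,\qquad \delta|\nabla\Phi|\le C\,,\qquad \lim_{\delta\to0}\delta|\nabla\Phi|=1\,.
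$$
\end{prop}

\begin{proof}
Near $\partial D$, the operator $y^{-1}\Div(\rho\nabla\,\cdot\,)$ is a uniformly elliptic operator on $\RR^3$ acting on axisymmetric functions. Moreover $|\tau|/y\in L^r_{loc}(\RR^3)$ for some $r>3/2$. So the estimates of~\cite[Chapter~8]{gt} hold up to $\partial D$.

{\bf Step 1: existence.} As in Proposition~\ref{nec}, for every line $\xi=\RR v$,
\begin{equation}\label{flux}
\int_D\Div\big(\rho\nabla(B_v\circ\Phi_0)\big)=1-2m(\xi)\,.
\end{equation}
In the static case this says that $\int\tau=0$. The linear equation $\Div(\rho\nabla V)=-\tau$ then has a bounded solution, and we translate $\Phi_0$ by $V$ along $\gamma$.

Otherwise, solve the Dirichlet problem with boundary values $\Phi_0$ on an exhaustion of $D$ by disks~\cite{ham}. Call the solutions $\Phi_j$ and let $d_j=d(\Phi_j,\Phi_0)$, extended by zero. We claim that $M_j=\sup d_j$ is bounded, even if $\rho$ varies with $j$. Suppose that $M_j\to\infty$, and pass to a subsequence along which the weights and the model maps converge.

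Since $\Div(\rho\nabla d_j)\ge-|\tau|$, we have $M_j\le C(1+\|d_j\|_{L^2})$. Hence $\sup d_j\ge cM_j$ on a fixed compact subset of $D$. Integrating
$$
\Div\big(\rho\nabla\tfrac12d_j^2\big)\ge\rho\,(|\nabla\Phi_j|-|\nabla\Phi_0|)^2-|\tau|\,d_j
$$
shows that $\Phi_j$ has energy $O(M_j)$ on compact sets. By the Poincar\'e inequality and the subharmonicity of the distance to a point, its oscillation there is $O(\sqrt{M_j})$. So a subsequence converges locally uniformly to one ideal point $\xi=\RR v$.

Let $u_j$ be the unit vector at $\Phi_0$ pointing away from $\Phi_j$, so that $u_j\to\nabla B_v$. By~\eqref{hess},
$$
\Div(\rho\nabla d_j)\ge\rho\,|d\Phi_0^\perp|^2\tanh d_j+\langle u_j,\tau\rangle\,,
$$
where the right hand side is read as $-|\tau|$ if $d_j=0$. Integrating and using Fatou's lemma, we find that the integral in~\eqref{flux} is nonpositive. This contradicts admissibility.

Thus $M_j$ is bounded. The interior estimates for harmonic maps with bounded image~\cite{gh} give a limit $\Phi$, with $\delta|\nabla\Phi|\le C$. Uniqueness is Lemma~\ref{hu}, and continuity follows by compactness.

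{\bf Step 2: blow--ups.} Rescale $\Phi$ around points tending to $\partial D$, and compose with isometries of $\HH$. Every limit $\Psi$ is a $y$--harmonic map on the half--plane, at bounded distance from $\gamma\circ U$. Here $\gamma$ is a geodesic, and $U$ is $\log y$ or a horizontal translate of $\log\tan\frac\theta2$. We claim that
\begin{equation}\label{liou}
\Psi=\gamma(U+\mathrm{const})\,.
\end{equation}
Suppose that $\sup d(\Psi,\gamma)>0$. Rescaling once more along a maximizing sequence, we obtain a map of the same kind for which the supremum is attained. Its distance to $\gamma$ is then a positive constant. As this distance function is strictly convex along the equidistant curves, the map is constant. This is impossible, since $U$ is unbounded.

So $\Psi=\gamma(U+V)$, where $V$ is bounded and harmonic on $\RR^3$ minus a line, hence constant. This proves~\eqref{liou}. In particular $y|\nabla\Psi|=1$, which gives the last assertion.
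\end{proof}

\section{Existence}\label{s-ex}

We look for $h$ in the form $h=e^{2\nu}|dz|^2$. The second equation in~\eqref{E} says that $f=6\rho e^{2\nu}$. Define $\mu$ by $f=\rho^{1/2}e^\mu$, and let $H=g_\HH(\Phi_z,\Phi_z)$, extended bilinearly. The trace and the trace--free part of the third equation become
\begin{align}
-\Delta\mu&=\frac t2|\nabla\Phi|^2+\frac f{2\rho}\,,\label{mu}\\
Q&:=\rho_{zz}-\mu_z\rho_z+\frac t2\rho H=0\,.\label{Q}
\end{align}
A $\rho$--harmonic map satisfies $4(\rho H)_{\bar z}=-\rho_z|\nabla\Phi|^2$. Consequently, when $f=\rho^{1/2}e^\mu$,
\begin{equation}\label{bianchi}
4Q_{\bar z}=-\rho_z\Big(\Delta\mu+\frac t2|\nabla\Phi|^2+\frac f{2\rho}\Big)\,.
\end{equation}

\begin{lemma}\label{apriori}
There is a universal $N_0$ with the following property. Consider a solution of~\eqref{E} on $D$ with $K\le1$, where $\rho\in C^2(\bar D)$ vanishes on $\partial D$, $\int f=1$ and $\int zf=0$. Then $\rho\in\mathcal W_{N_0}$.
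\end{lemma}

\begin{proof}
It suffices to prove the bounds after a M\"obius transformation moving $o$ to $0$. Indeed, once $f$ is bounded, the transformation restoring $\int zf=0$ lies in a compact set.

{\bf Step 1: $\rho_*\ge c$.} The superlevel sets of $\rho$ are compact and convex for $h$. So every point is reached by a geodesic from $o$, whose length is at most $\pi/2$ by Lemma~\ref{conc}. Along it $\psi'\le0$ and $K\ge\psi''$. If $J\,dr\,d\theta$ is the area element, then, as in the weighted Bishop inequality~\cite{ww},
$$
(r^2J'/J)'\le1-r^2\psi''\,,\qquad\text{and hence}\qquad J'/J+\psi'\le1/r\,.
$$
Thus $\rho J\le\rho_*r$, and $1=6\int\rho\,dA\le C\rho_*$.

{\bf Step 2: $\rho\ge c\delta$.} We have $\int|\nabla\rho|^2=\int f\rho\le\rho_*$. So the connected set $\{\rho\ge\rho_*/2\}$, which contains $0$, has bounded capacity in $D$. By Gr\"otzsch's inequality it lies in a disk $\{|z|\le r_0\}$, with $r_0<1$ universal. Let $A(u)=\int_{\{\rho>u\}}f=\int_{\{\rho=u\}}|\nabla\rho|$. By~\eqref{k} and the coarea formula, $-A'\le3A/(2(\rho_*-u))$. Hence $A(\rho_*/2)\ge2^{-3/2}$, and Green's formula gives $\rho\ge c\delta$.

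{\bf Step 3: interior bounds.} Since $K\le1$, we have $\Delta(2\nu-\psi/3)\ge0$. So $f\rho^{-4/3}$ is subharmonic, and it is locally bounded by Step~2. As $\int f=1$, the function $\rho$ is bounded in every $L^r$. Hence $f$ is locally bounded in every $L^r$, and then $\rho$ and $f$ are locally bounded. In particular $\rho_*\le C$.

{\bf Step 4: boundary bounds.} For $|z|\ge r_0$, inequality~\eqref{k} gives $0\le-\Delta\rho\le C|\nabla\rho|^2$. Then $e^{C\rho}-1$ is subharmonic there, so $\rho\le C\delta$. The interior gradient estimate for this differential inequality~\cite{heinz}, applied on disks of radius $\delta/2$, gives $|\nabla\rho|\le C$. Hence $f\le C$.
\end{proof}

\begin{prop}\label{degree}
For every $t_0<1$, system~\eqref{E} with $t=t_0$ has a solution with $\rho\in\mathcal W_{N_0}$ and with $\Phi$ as in Proposition~\ref{harm}.
\end{prop}

\begin{proof}
Fix $0<a<a'<(1-t_0)/2$. Let $\mathcal X$ be the affine space of $f\in C^{0,a}(\bar D)$ which vanish on $\partial D$ and satisfy $\int f=1$ and $\int zf=0$. Let $\rho\in C^{2,a}(\bar D)$ be the Green potential of $f$. For $N$ large, put
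$$
\mathcal U=\big\{f\in\mathcal X:\ \|f\|_{C^{0,a}}<N\,,\ \min\rho/\delta>1/N\big\}\,.
$$

{\bf Step 1: a compact homotopy.} Let $f\in\overline{\mathcal U}$ and $t\in[0,t_0]$, and let $\Phi$ be given by Proposition~\ref{harm}. Set $\varpi=\rho_{\bar z}/(|\rho_z|^2+\rho^2)$. Then $1-\varpi\rho_z=O(\delta^2)$ and $\varpi_{\bar z}=O(\delta^a)$. We look for a real solution $\mu$ of~\eqref{mu} such that
\begin{equation}\label{bc}
\Upsilon:=\mu_z-\tfrac t2\varpi\rho H\in C(\bar D)\,,\qquad \operatorname{Re}(z\Upsilon)\ \text{ is affine on }\partial D\,.
\end{equation}
In terms of $\Upsilon$, equation~\eqref{mu} reads
$$
\Upsilon_{\bar z}=-\tfrac t8(1-\varpi\rho_z)|\nabla\Phi|^2-\frac{f}{8\rho}-\tfrac t2\varpi_{\bar z}\,\rho H=O(\delta^{a-1})\,.
$$
The Cauchy transform gives a solution which is H\"older continuous on $\bar D$. By the Schwarz formula we may add a holomorphic function to make $\operatorname{Re}(z\Upsilon)$ constant on $\partial D$. The $\bar z$--derivative of $\Upsilon+\frac t2\varpi\rho H$ is real, so this function is $\mu_z$ for a real $\mu$.

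Conditions~\eqref{mu} and~\eqref{bc} determine $\mu$ up to an affine function $l$. We fix $l$ by requiring that
$$
\mathcal T_t(f):=\rho^{1/2}e^\mu
$$
have integral one and barycenter zero. This amounts to minimizing the strictly convex, proper function $l\mapsto\int\rho^{1/2}e^{\mu+l}-l(0)$.

Since $|H|\le\frac14|\nabla\Phi|^2$, Proposition~\ref{harm} gives, uniformly as $\delta\to0$,
\begin{equation}\label{gradmu}
|\nabla\mu|\le\frac{t+o(1)}{2\delta}\,.
\end{equation}
Hence $\mathcal T_t(f)\le C\delta^{a'}$ and $|\nabla\mathcal T_t(f)|\le C\delta^{a'-1}$. So $\mathcal T:[0,t_0]\times\overline{\mathcal U}\to\mathcal X$ is compact. It is continuous by Proposition~\ref{harm} and dominated convergence.

{\bf Step 2: fixed points are solutions.} A fixed point is positive and smooth in $D$. By~\eqref{bianchi}, $Q$ is holomorphic. Also $Q=\rho_{zz}-\Upsilon\rho_z+O(\delta)$ is continuous on $\bar D$. On $\partial D$ we have $\rho=\Delta\rho=0$, which gives
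$$
\operatorname{Re}(z^2Q)=\tfrac12|\nabla\rho|\,l\,,\qquad l=1+\operatorname{Re}(z\Upsilon)\,.
$$
The left hand side is orthogonal on $\partial D$ to all affine functions, in particular to $l$. Hence $l=0$, and then $Q=0$.

{\bf Step 3: there are no fixed points on $\partial\mathcal U$.} We have $4Ke^{2\nu}=t|\nabla\Phi|^2-|\nabla\psi|^2$. As $t<1$, this is negative near $\partial D$. By Lemma~\ref{boch} and the maximum principle, $K\le1$. Thus $\rho\in\mathcal W_{N_0}$, and the constants below do not depend on $N$.

Near $\partial D$ we can solve~\eqref{Q} for $\mu_z$. Since $\nabla^2\rho$ is bounded in $L^4$, this bounds $f$ in the scale invariant $C^{0,1/2}$ norm on disks of radius $\delta/2$. On such a disk $\rho$ differs from an affine function by $O(\delta^{7/4})$. So Schauder estimates give
\begin{equation}\label{d2}
|\nabla^2\rho|\le C\delta^{-1/4}\,.
\end{equation}
Now~\eqref{Q} yields~\eqref{gradmu}, and~\eqref{mu} bounds $\nabla\mu$ on compact sets. Hence $\|f\|_{C^{0,a}}\le C$, and we choose $N>\max(C,N_0)$.

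{\bf Step 4: the degree at $t=0$.} In this case $Q=0$ says that the vector field $X=e^{-\mu}\rho_{\bar z}$ is holomorphic. It is normal to $\partial D$, so $X=b-cz+\bar bz^2$ with $c$ real. After a M\"obius transformation moving $o$ to $0$ we have $b=0$, so $\rho$ is radial. By the mean value property, the condition $\int zf=0$ forces this transformation to be a rotation.

With $r=|z|$ we thus have $\rho_r=-2cre^\mu$. The equation $-\Delta\rho=\rho^{1/2}e^\mu$ gives $4c=\rho_*^{1/2}$ at $r=0$, and then
\begin{equation}\label{ode}
r\rho_r=\tfrac43\big(\rho_*^{-1/2}\rho^{3/2}-\rho_*\big)\,,\qquad\rho(1)=0\,,\qquad 1=\int f=\tfrac{8\pi}3\rho_*\,.
\end{equation}
This problem has exactly one solution. It is smooth at the origin, and it is a fixed point by~\eqref{bianchi}.

The map $\mathcal T_0$ is $C^1$, as it does not involve $\Phi$. Let $\dot f$ lie in the kernel of $I-D\mathcal T_0$ at this point. Linearizing Step~2 gives $\dot Q=0$, so $\dot X=\dot b-\dot cz+\overline{\dot b}z^2$. Subtract the infinitesimal M\"obius variation of the solution with the same $\dot b$. The remainder has radial $\dot\rho$, so it does not move the barycenter. Neither does $\dot f$, hence the M\"obius variation is zero. Linearizing~\eqref{ode} now gives first $\dot\rho_*=0$ and then $\dot\rho=0$.

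The Leray--Schauder degree of $I-\mathcal T_t$ on $\mathcal U$ is therefore $\pm1$, and $\mathcal T_{t_0}$ has a fixed point.
\end{proof}

For the last step we need the removable singularity theorem (see~\cite[Theorem~5.1]{bkn} and~\cite{smy}). \emph{An Einstein metric on a punctured ball in $\RR^4$, uniformly equivalent to the Euclidean metric and with square integrable curvature, extends smoothly across the puncture in suitable coordinates.}

\begin{proof}[Proof of Theorem~\ref{main}]
Only existence remains, and we may assume $|m|=1$. Let $t_0\to1$ in Proposition~\ref{degree}. The bounds in Proposition~\ref{harm}, in~\eqref{gradmu} and in~\eqref{d2} are uniform. So we obtain a solution of~\eqref{E} with $t=1$ satisfying the same bounds, with fluxes $m$. We must check the boundary conditions of Definition~\ref{def}.

{\bf Step 1: edges.} Near an interior point of $I_i$ put $\rho=yr$ and $V=B_i-\psi$. Then
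$$
g=e^{2\nu}(dx^2+dy^2)+y^2r^2e^V(d\phi_1+\eta\,d\phi_2)^2+e^{-V}d\phi_2^2\,,
$$
and the equations are
\begin{gather}
\Delta r+\frac2yr_y=-6e^{2\nu}r\,,\qquad\Div(\rho^3e^{2V}\nabla\eta)=0\,,\qquad\Div(\rho\nabla V)=f+\rho^3e^{2V}|\nabla\eta|^2\,,\label{sys}\\
2\nu_\zeta\rho_\zeta=\rho_{\zeta\zeta}+\rho_\zeta V_\zeta+\tfrac12\rho\,\big(V_\zeta^2+\rho^2e^{2V}\eta_\zeta^2\big)\,.\label{nu}
\end{gather}
Equations~\eqref{sys} are uniformly elliptic for axisymmetric functions on $\RR^4$, $\RR^5$ and $\RR^3$, respectively. By Proposition~\ref{harm}, $V$ is bounded and $|\eta|\le C/y$.

Caccioppoli's inequality, with cutoffs shrinking to the axis, shows that $\eta$ has finite energy in $\RR^5$. So $\eta$ is a weak solution across the axis. It is therefore bounded, and $|\nabla\eta|\le C/y$. The right hand side of the equation for $V$ is then bounded. Hence $V$ is H\"older continuous, with $|\nabla V|\le Cy^{a-1}$ for some $a>0$. By~\eqref{nu} and~\eqref{d2}, $\nu$ is H\"older continuous as well.

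If $\nu\in C^{j,a}$ as an even function of $y$, Schauder estimates for~\eqref{sys} give $r,\eta,V\in C^{j+2,a}$. Then~\eqref{nu} gives $\nu\in C^{j+1,a}$. So all four functions are smooth and even in $y$. On $y=0$, equation~\eqref{nu} reduces to $\nu_x=r_x/r+V_x/2$. Hence $\kappa_i=re^{V/2-\nu}$ is constant along $I_i$. These are the conditions for $g$ to be smooth when $\phi_1$ has period $2\pi/\kappa_i$.

{\bf Step 2: vertices.} Divide by the lattice of Definition~\ref{def}, and use coordinates $w\in\mathbb C^2$ with $\zeta=(|w_1|+i|w_2|)^2$. By Step~1, $g$ is a smooth Einstein metric on a punctured ball.

The estimates of Step~1 hold uniformly for the rescalings of $g$ on dyadic annuli. By~\eqref{liou} and~\eqref{nu}, in any limit $\rho$ is a multiple of $y$, $\Phi=\gamma(\log\tan\frac\theta2+c_1)$ and $e^{2\nu}=c_2/|\zeta|$. The constants $c_1,c_2$ are determined by $\kappa_i$, $\kappa_{i+1}$ and the value of $|\nabla\rho|$ at the vertex. So the rescalings converge smoothly to one fixed multiple of $|dw|^2$.

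In particular $g$ is uniformly equivalent to the Euclidean metric. The boundary terms of the Chern--Gauss--Bonnet formula on small spheres are also bounded. As $g$ is Einstein, its curvature is square integrable, and the puncture is removable. The isometric torus action extends with the metric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{var}]
All the estimates above are locally uniform in $m$. With uniqueness, this shows that the $\kappa_i(m)$ are continuous. Theorem~\ref{ineq} says that $(\log(m_i/\kappa_i^2))_i$ is a subgradient of $\mathcal F$ at $m$. Hence $\mathcal F$ is convex and $C^1$, and the gradient of $\mathcal F-\sum(m_i\log m_i-m_i)$ is $(-2\log\kappa_i)_i$.
\end{proof}

\section{Concluding remarks and open questions}\label{s-open}

We end with two consequences of Theorem~\ref{main} and two questions.

\begin{enumerate}
\item Suppose that $v_{i+1}=\pm Av_i$ for some $A\in SL_2(\mathbb Z)$, and that consecutive $v_i$ form bases of $\mathbb Z^2$. Take all $m_i$ equal. By uniqueness the solution inherits the cyclic symmetry, so all $\kappa_i$ can be normalized to $1$. Thus such an action has \emph{exactly one} invariant Einstein metric with spheres of equal area, up to equivariant homothety. This applies to $\#k(\SS^2\times\SS^2)$ and to $k\CP^2\#(2k+1)\overline{\CP}{}^2$, where existence is already known~\cite{ozu,ls2,bl,cs}.

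\smallskip
\item In the static case $G$ is diagonal. Changing the sign of one entry gives a static axisymmetric vacuum spacetime with positive cosmological constant. The edges are alternately horizons and segments of the axis, possibly with struts. Theorem~\ref{main} classifies these spacetimes for any number of horizons. Binary black holes of this kind were found numerically in~\cite{dgsw}.

\smallskip
\item We have not proved that a given action carries at most one smooth Einstein metric. Two such metrics would have to differ in the ratios of their areas. Is $\mathcal F-\sum m_i\log m_i$ strictly convex on $\{|m|=1\}$? By Corollary~\ref{var}, this would exclude that possibility for nonstatic actions.

\smallskip
\item Lemma~\ref{cal} uses only the bound $2E\le3p+12$, which is weaker than~\eqref{K1}. Is there a version of Theorem~\ref{ineq} for rotating black holes with positive cosmological constant?
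\end{enumerate}

\end{document}
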